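\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bE}{\mathbf E}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\WW}{\mathbb W}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\dist}{dist}

\title{A non-Gaussian scaling limit of the 4D parabolic Anderson model
with exclusion interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

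\begin{document}
\maketitle

\begin{abstract}
We study the equation $\partial_tu=\Delta u-\beta\xi u$ on $\Z^4$, where $\xi$ is the
symmetric simple exclusion process. Four is the critical dimension of this model. We show
that a random scaling limit appears when space is rescaled by $N$, time by
$N^2\sqrt{\log N}$, and $\beta$ is of order $(\log N)^{-1/4}$. The limit is the
measure-valued stochastic heat equation of Mueller and Tribe, whose noise is white in time
with spatial covariance $|x|^{-2}$. Convergence holds on the whole space for every coupling
strictly below an explicit threshold given by Hardy's inequality. Above this threshold the
second moment diverges, and at large coupling the normalised solution tends to zero.

For a random walk killed by the exclusion particles, this identifies $\exp(c\beta^{-4})$ as
the time scale on which the spatially averaged survival probability becomes random. The proof
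uses a bound on cumulants of the exclusion process that is summable over their order, a
renormalisation flow for the diffusivity, and a Cram\'er--Rao inequality on path space.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The subject of this article is the parabolic Anderson model
\begin{equation}\label{e:PAM}
\partial_tu(t,x)=\Delta u(t,x)-\beta\,\xi_t(x)\,u(t,x),\qquad t\ge0,\quad x\in\Z^d,
\end{equation}
with $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$ and a small coupling $\beta>0$. The potential
$\xi$ is the symmetric simple exclusion process: the values $\xi_t(x),\xi_t(y)\in\{0,1\}$ at
the two ends of each edge are exchanged at rate one. We take $\xi$ stationary, with Bernoulli
product marginal of density $\rho\in(0,1)$, and write $\bE$ for its expectation. We also set
\[
\sigma=\rho-\xi,\qquad \chi=\rho(1-\rho),\qquad p_t=e^{t\Delta},
\]
so that $\bE\,\sigma_t(x)\sigma_s(y)=\chi p_{|t-s|}(x-y)$.

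Under diffusive rescaling by $N$, the coupling in \eqref{e:PAM} becomes $\beta N^{2-d/2}$.
Erhard and Hairer \cite{EH} kept this quantity fixed in $d=3$ and proved that, on a torus, the
renormalised solution converges to a continuum parabolic Anderson model whose potential is
the Ornstein--Uhlenbeck fluctuation field of $\xi$. The case $d=2$ is treated in \cite{EHX}.
These proofs use regularity structures, which require $d<4$. In $d=4$ the coupling is scale
invariant, and the question is whether any random limit survives.

The following heuristic shows where to look for one. To second order in $\beta$, averaging the
Feynman--Kac formula over $\xi$ gives a path $X$ the weight
\[
\exp\Big(\chi\beta^2\iint_{s<t}p_{t-s}(X_t-X_s)\,ds\,dt\Big).
\]
In $d=4$, every dyadic range of $t-s$ adds about $\beta^2$ to the inverse diffusivity of the
path, which is therefore of order $M=1+\beta^2\log T$ at time $T$. Two paths at distance $N$
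interact at rate $\beta^2N^{-2}$ and stay at that distance for a time $MN^2$, so their total
interaction is $\beta^2M$. In the customary weak coupling regime $\beta^2\log N\approx1$ this
tends to zero. It becomes of order one only when $\beta^4\log N\approx1$. By then the path is
much slower than the particles. It only feels time integrals of $\xi$, and their covariance is
the Green's function, a multiple of $|x|^{-2}$.

There are two obstacles to making this rigorous.
\begin{itemize}
\item[(1)] Over exponentially long times no cumulant of $\xi$ can be discarded. One needs
bounds that can be summed over the order, uniformly along arbitrary paths.
\item[(2)] The natural expansion parameter $\beta^2\log N$ diverges. The diffusivity has to be
followed all the way to zero, and the attraction between two paths has to be compared with it
at every scale.
\end{itemize}
Our first result removes the first obstacle. For $z=(t,x)\in\R\times\Z^d$ put
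\[
\|z\|=(|t|+|x|^2)^{1/2},\qquad \Theta(z)=(1+\|z\|^2)^{-d/2},
\]
and let $\int dz$ mean integration in time and summation in space. Let $\mathfrak T_{k,m}$ be
the set of trees on $\{1,\dots,k+m\}$ in which the last $m$ vertices have degree four.

\begin{theorem}\label{thm:cumu}
For every $d\ge1$ there is a constant $C$ such that, for all $k\ge2$ and all space-time points
$z_1,\dots,z_k$, the joint cumulant obeys
\[
\big|\bE_c\{\xi(z_i)\}_{i\le k}\big|\le C^k\sum_{m<k}\frac1{m!}
\sum_{\mathsf T\in\mathfrak T_{k,m}}\int\prod_{\{i,j\}\in\mathsf T}\Theta(z_i-z_j)\,
dz_{k+1}\cdots dz_{k+m}.
\]
\end{theorem}

\begin{remark}
In \cite[Thm~1.1]{EH}, cumulants are bounded by products of $\Theta^{1/2}$ along cycles, with
an unspecified dependence on $k$. The tree structure and the constant $C^k$ are what make the
cumulant expansion converge here.
\end{remark}

We turn to the scaling limit. Let $d=4$, fix $\gamma>0$, and define $\beta$, $M$ and $T$ as
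functions of $N$ by
\begin{equation}\label{e:scaling}
\chi\beta^2=\frac{4\pi^2\gamma}{\sqrt{\log N}},\qquad M=\frac\gamma2\sqrt{\log N},\qquad T=MN^2 .
\end{equation}
Let $E_x$ denote expectation for the random walk $X$ with generator $\Delta$ started at $x$, and let
$\mathcal S(t)=\bE E_0\exp(-\beta\int_0^t\xi_s(X_s)\,ds)$. Given a function $u_0$ on $\R^4$,
let $u^N$ solve \eqref{e:PAM} with initial condition $u_0(\cdot/N)$. The rescaled solution and
the rescaled noise are
\begin{align*}
\mathcal U^N_t(\psi)&=\frac{N^{-4}}{\mathcal S(Tt)}\sum_xu^N(Tt,x)\,\psi(x/N),\\
F^N(\varphi)&=\frac{\beta}{\gamma N^4}\int\sum_x\varphi(t/T,x/N)\,\sigma_t(x)\,dt,
\qquad\varphi\in C_c(\R\times\R^4).
\end{align*}
The limit is the It\^o equation
\begin{equation}\label{e:MT}
\partial_tu=\Delta u+\gamma\,uF,\qquad E\,F(t,x)F(s,y)=\frac{\delta(t-s)}{|x-y|^2},\qquad x\in\R^4 .
\end{equation}
For $\gamma<\sqrt2$ its solution was constructed by Mueller and Tribe \cite{MT}; see
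Section~\ref{s:limit}. The equation is scale invariant, and its solutions are random measures
that are singular with respect to Lebesgue measure.

\begin{theorem}\label{thm:main}
Let $d=4$ and let $N\to\infty$ with \eqref{e:scaling}. Below, $t>0$ and $u_0,\psi$ are bounded
continuous functions, at least one of which has compact support.
\begin{itemize}
\item[(a)] If $\gamma<\sqrt2$, then any finite collection of variables $\mathcal U^N_t(\psi)$
and $F^N(\varphi)$ converges in law to the corresponding collection $u_t(\psi)$, $F(\varphi)$,
where $u$ solves \eqref{e:MT} with initial condition $u_0$. Second moments converge as well.
\item[(b)] If $\gamma>\sqrt2$, $u_0=1$ and $0\le\psi\not\equiv0$, then
$\bE\,\mathcal U^N_t(\psi)^2\to\infty$.
\item[(c)] There is a numerical constant $\gamma_\star$ such that $\mathcal U^N_t(\psi)\to0$ in
probability if $\gamma>\gamma_\star$.
\end{itemize}
\end{theorem}

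The theorem has the following meaning for a walk that is killed at rate $\beta$ while it shares
a site with a particle. Its annealed survival probability is $\mathcal S$. Start it from a
distribution proportional to $u_0(\cdot/N)$, where $u_0$ is a continuous, compactly supported
probability density. At the times $Tt$, for which
\[
\log (Tt)\sim\frac{32\pi^4\gamma^2}{\chi^2\beta^4},
\]
the ratio of the quenched to the annealed survival probability converges in law to the
non-degenerate variable $u_t(\R^4)$ if $\gamma<\sqrt2$, and to zero if $\gamma>\gamma_\star$.
Theorem~\ref{thm:paths} below gives the corresponding limit for the whole surviving trajectory.

\begin{remark}
We do not determine the limit in law for $\sqrt2\le\gamma\le\gamma_\star$. Nor do we prove
tightness in $t$ or treat point mass initial conditions.
\end{remark}

\begin{remark}
For survival among moving traps and annealed Lyapunov exponents we refer to \cite{DGRS,GHM}.
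When the traps are independent walks, a quenched scaling limit in $d=1$ is proved in \cite{SSSX}
and an annealed invariance principle in $d\ge6$ in \cite{ADS}. Critical equations have mostly
been studied at couplings of order $(\log N)^{-1/2}$, as in \cite{CET,DHL}. For the
four-dimensional Anderson model with static white noise, this regime leads to vanishing
Gaussian fluctuations \cite{GR,DS}. The main example of a non-Gaussian limiting field is the
critical two-dimensional stochastic heat flow \cite{CSZ}, where the noise is independent in time
and the diffusivity needs no renormalisation. The slowing down of a particle by a field to
which it is coupled is familiar in physics \cite{DD}. We are not aware of earlier work on the
scaling \eqref{e:scaling} or on the link between \eqref{e:PAM} and \eqref{e:MT}.
\end{remark}

Section~\ref{s:cumu} proves Theorem~\ref{thm:cumu}, and Section~\ref{s:ann} uses it to integrate
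out $\xi$. Section~\ref{s:ren} shows that one annealed path converges to Brownian motion.
Section~\ref{s:second} controls the interaction of two paths, and Section~\ref{s:id} identifies
the limit.

\subsection{Notations}

From Section~\ref{s:sum} onwards $d=4$. We fix a macroscopic time $\bar t>0$ and put
$\bar T=\bar tT$. Constants $C,c$ may depend on $\rho,\gamma,\bar t$, but not on $N$, and $N$ is
always large. We will often use
\begin{equation}\label{e:rel}
\log T\asymp\beta^{-4},\qquad \frac{\chi\beta^2\log T}{16\pi^2}\sim M,\qquad
\chi\beta^2M=2\pi^2\gamma^2 .
\end{equation}
Write $g_t(x)=(4\pi t)^{-2}e^{-|x|^2/4t}$. In every dimension $p_t(x)\le C\Theta(t,x)$, and in $d=4$
\begin{equation}\label{e:HK}
|p_t(x)-g_{1+t}(x)|\le C\,\Theta(t,x)^{5/4}.
\end{equation}
For $|x|^2\le(1+t)^{6/5}$ this follows from the local limit theorem, whose error is
$O((1+t)^{-3})$ \cite[Ch.~2]{LL}. For larger $x$ both kernels are at most $Ce^{-c|x|^{1/3}}$.

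\subsection{The limiting equation}\label{s:limit}

For space-time measures $\mu=\mu_t(dx)\,dt$ and $\mu'$ set
\[
\langle\mu,\mu'\rangle=\int dt\iint|x-y|^{-2}\mu_t(dx)\,\mu'_t(dy).
\]
Then $F$ is the centred Gaussian field with covariance $\langle\cdot,\cdot\rangle$. We write
$\mathcal E(\varphi)=\exp(F(\varphi)-\frac12\langle\varphi,\varphi\rangle)$, and
$\delta_B=\one_{[0,\bar t]}(t)\,\delta_{B_t}(dx)\,dt$ for a path $B$.

Let $D$ be Brownian motion in $\R^4$ with generator $2\Delta$. The function
$h=(1+8t/|x|^2)^{1/2}\ge1$ satisfies $\partial_th\ge2\Delta h+2|x|^{-2}h$ away from the origin,
which $D$ never hits. It\^o's formula thus gives the following form of Hardy's inequality:
\begin{equation}\label{e:Hardy}
E\Big[\exp\Big(2\int_0^t|D_s|^{-2}ds\Big)\,\Big|\,D_0=x\Big]\le(1+8t/|x|^2)^{1/2}.
\end{equation}
If the factor $2$ is replaced by any larger number, the left-hand side is infinite \cite{BG}.

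Let $\WW$ be the law of Brownian motion with generator $\Delta$ on $[0,\bar t]$, started from
Lebesgue measure. A \emph{test functional} is a bounded measurable function $f$ of c\`adl\`ag
paths on $[0,\bar t]$, continuous for the uniform norm, such that either the initial point or
the final point is bounded on $\{f\ne0\}$. Let $\gamma<\sqrt2$ and let $\varrho_\eps$ be a
radial spatial mollifier. Since $|x|^{-2}$ is superharmonic, mollification decreases it. By
\eqref{e:Hardy} and dominated convergence, the variables
$\int f(B)\,\mathcal E(\gamma\varrho_\eps*\delta_B)\,\WW(dB)$ are therefore Cauchy in $L^2$.
Their limit $Z(f)$ is a function of $F$ and satisfies
\begin{equation}\label{e:Z}
\begin{split}
E\,Z(f)\mathcal E(\varphi)&=\int f(B)\,e^{\gamma\langle\delta_B,\varphi\rangle}\,\WW(dB),\\
E\,Z(f)^2&=\iint f(B)f(B')\,e^{\gamma^2\langle\delta_B,\delta_{B'}\rangle}\,\WW(dB)\,\WW(dB').
\end{split}
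\end{equation}
We define $u_{\bar t}(\psi)=Z(f)$ for $f(B)=u_0(B_0)\psi(B_{\bar t})$. Expanding the first
identity in powers of $\varphi$ shows that its Wiener chaos expansion is the series obtained by
iterating the mild form of \eqref{e:MT}. This is the solution of \cite{MT}, where the generator
is $\frac12\Delta$ and the coupling constant is accordingly $\gamma/\sqrt2$.

\section{Proof of Theorem~\ref{thm:cumu}}\label{s:cumu}

For a bounded, compactly supported function $V$ on $\R\times\Z^d$ let
\[
\Lambda(V)=\log\bE\exp\int V(z)\sigma(z)\,dz .
\]
We first derive a quadratic evolution equation that computes $\Lambda$ as a formal power series
in $V$. We then bound each term of its iteration by a permanent. Finally we sum the series.

\subsection{A closed equation}

Let $\mathcal A$ consist of the functions $U=\sum_AU(A)\sigma^A$ of the configuration, where
$\sigma^A=\prod_{x\in A}\sigma_x$, the sets $A\subset\Z^d$ have bounded cardinality, and the
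coefficients are summable. The mean of $U$ is $U(\emptyset)$. We equip $\mathcal A$ with the
commutative product and the operators
\[
\sigma^A\diamond\sigma^B=\one_{A\cap B=\emptyset}\,\sigma^{A\cup B},\qquad
\partial_x\sigma^A=\one_{x\in A}\,\sigma^{A\setminus\{x\}}.
\]
Taking logarithms for such a product is the coupled cluster ansatz from the theory of quantum
spin systems, compare \cite{KT,Yar}. If $L$ is the exclusion generator, then
$e^{tL}\sigma^A=\sum_Bp_t(A,B)\sigma^B$, where $p_t(A,B)$ is the transition probability of $|A|$
exclusion particles.

Let $h_t$ be the conditional expectation of $\exp\int_{-\infty}^t\sum_xV_s(x)\sigma_s(x)\,ds$
given $\xi_t$. By reversibility, $\partial_th=Lh+\sum_xV_t(x)\sigma_xh$. Hence $h_t$ is a formal
series in $V$ with values in $\mathcal A$ and constant term $1$, and we may write
$h_t=\exp_\diamond U_t$. The map $U\mapsto U(\emptyset)$ is multiplicative for $\diamond$, so
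$U_t(\emptyset)=\Lambda(V)$ for large $t$.

\begin{lemma}
With all products taken in the sense of $\diamond$, and the first sum running over edges,
\begin{equation}\label{e:U}
\begin{split}
\partial_tU=LU&-\sum_{\{x,y\}}\sigma_x\sigma_y(\partial_xU-\partial_yU)^2\\
&+\sum_xV_t(x)\big[\sigma_x+\chi\,\partial_xU+(2\rho-1)\sigma_x\partial_xU
-\chi\,\sigma_x(\partial_xU)^2\big].
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
We have $\partial_tU=e^{-U}\diamond\partial_th$. The exchange $\pi$ of the sites $x$ and $y$ is
an automorphism for $\diamond$, so this edge contributes $\exp_\diamond(\pi U-U)-1$. Here
$\pi U-U=(\sigma_y-\sigma_x)\diamond b$, where $b$ is $\partial_xU-\partial_yU$ with all
monomials containing $\sigma_x$ or $\sigma_y$ removed. The $\diamond$-square of
$\sigma_y-\sigma_x$ is $-2\sigma_x\sigma_y$ and its cube is zero. The removed monomials are
killed by $\sigma_x\sigma_y$, so we obtain the first line.

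Next write $U=U^0+\sigma_x\diamond a$ with $a=\partial_xU$, so that
$e^{\pm U}=e^{\pm U^0}\diamond(1\pm\sigma_x\diamond a)$. Pointwise,
$\sigma_x^2=\chi+(2\rho-1)\sigma_x$. The pointwise product of $\sigma_x$ and $e^U$ is therefore
$e^{U^0}\diamond(\sigma_x+\chi a+(2\rho-1)\sigma_x\diamond a)$. Multiplying by $e^{-U}$ gives
the second line.
\end{proof}

\subsection{Bounding histories by permanents}

Expand the square in \eqref{e:U} and iterate Duhamel's formula. The terms are indexed by
\emph{histories}. A history is a rooted tree with ordered children, in which each vertex carries
a time, later than those of its children, and one of the monomials from the sums in \eqref{e:U}.
A vertex has one child for each occurrence of $U$ in its monomial. We call it \emph{internal}
if it comes from the first sum and \emph{external} otherwise. Leaves are external and internal
vertices have two children, so there are fewer internal vertices than external ones.

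Each factor $\sigma_x$ in a history is a \emph{source} and each $\partial_x$ is a \emph{sink}.
Both are located at the site $x$ and at the time of their vertex. For a source $i$ and a sink
$j$ put $P_{ij}=p_{t_j-t_i}(x_i-x_j)$ if $i$ lies in the subtree on which $j$ acts, and
$P_{ij}=0$ otherwise. The \emph{value} of a history is the constant coefficient of the element
of $\mathcal A$ that it produces, with the factors $V$ left out. By counting degrees, it vanishes
unless the numbers of sources and sinks agree.

\begin{lemma}\label{lem:per}
A history with $n$ sources and $n$ sinks has a value of modulus at most $e^n\per P$.
\end{lemma}

\begin{proof}
For bounded $w\colon\Z^d\to[0,\infty)$ set $|U|(w)=\sum_A|U(A)|w^A$. We use Liggett's
comparison inequality \cite[Prop.~VIII.1.7]{Lig} in the form
\begin{equation}\label{e:Lig}
\sum_Bp_t(A,B)\,w^B\le(p_tw)^A .
\end{equation}
(It holds because $w_t=p_tw$ satisfies
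$(\partial_t-L)w_t^A=\sum_{\{x,y\}\subset A}(w_t(x)-w_t(y))^2w_t^{A\setminus\{x,y\}}\ge0$, where
$L$ acts on $A$ and the sum is over edges.) Thus, for $\lambda>0$,
\[
|e^{tL}U|(w)\le|U|(p_tw),\qquad|U\diamond U'|\le|U|\,|U'|,\qquad
|\partial_xU|(w)\le\lambda^{-1}|U|(w+\lambda\one_x).
\]
Choose a number $\lambda_j>0$ for each sink. By induction on the tree, the element $U$ produced
by a history and evolved up to time $t$ satisfies
\[
|U|(w)\le\prod_j\lambda_j^{-1}\prod_i\Big(p_{t-t_i}w(x_i)+\sum_jP_{ij}\lambda_j\Big).
\]
Take $w=0$. It remains to apply Gurvits' form \cite{Gur} of the van der Waerden inequality: every
nonnegative $n\times n$ matrix satisfies
\[
\inf_{\lambda>0}\frac{\prod_i(P\lambda)_i}{\prod_j\lambda_j}\le\frac{n^n}{n!}\per P.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cumu}]
Compare the terms of order $k$ in $\Lambda(V)=U_\infty(\emptyset)$. For almost all
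$z_1,\dots,z_k$, the cumulant of the $\sigma(z_i)$ is the total value of the histories whose
external vertices sit at these points. If there are $m<k$ internal vertices, their locations are
integrated against $\frac1{m!}dz_{k+1}\cdots dz_{k+m}$.

Apply Lemma~\ref{lem:per}, with $n\le4k$, and expand the permanent. A nonzero term matches each
sink with a source in the subtree on which it acts. Join the two corresponding vertices by an
edge. Every subtree is then joined to its parent vertex by exactly one edge, so by induction
these edges form a tree $\mathsf T$ on all $k+m$ vertices. An internal vertex has two sources
and two sinks, so $\mathsf T\in\mathfrak T_{k,m}$. The term is at most
$C^k\prod_{\{i,j\}\in\mathsf T}\Theta(z_i-z_j)$.

Conversely, $\mathsf T$ and the times determine the shape of the history. Its root is the latest
vertex, and its subtrees are the components left by removing that vertex from $\mathsf T$. The
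monomials, the order of the children, and the assignment of edges to sources and sinks leave a
bounded number of choices per vertex. Each $\mathsf T$ therefore occurs at most $C^k$ times.
This proves the bound for almost all times. It extends to all times since the cumulant is
continuous and $\log\Theta$ is uniformly continuous in time.
\end{proof}

\subsection{Summing the expansion}\label{s:sum}

Let $d=4$. Write $\|V\|_q=\sup_t\|V_t\|_{\ell^q}$, and $\mathfrak c(z_1,\dots,z_k)$ for the joint
cumulant of the $\sigma(z_i)$.

\begin{lemma}\label{lem:sum}
For all $k\ge0$ and all $z,z'$,
\[
\frac1{k!}\int|\mathfrak c(z,z',z_1,\dots,z_k)|\prod_{i=1}^k|V(z_i)|\,dz_i
\le C\,(C\|V\|_1)^k\,\Theta(z-z').
\]
If the integral is restricted to configurations in which some $z_i$ is at distance at least $R$
from both $z$ and $z'$, the bound holds with an additional factor $R^{-2/5}$.
\end{lemma}

\begin{proof}
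By Cayley's formula, $|\mathfrak T_{k+2,m}|\le C^{k+1}k!\,m!$ for $m<k+2$. It thus suffices to
treat one tree, with $n\le2k+3$ vertices. Some edge on the path from $z$ to $z'$ has length at
least $\|z-z'\|/n$, hence weight at most $n^4\Theta(z-z')$. Sum over the choice of this edge and
remove it. Two trees remain, rooted at $z$ and $z'$. In each of them all internal vertices have
three children, except for at most one \emph{defective} vertex with two. Replace $\Theta$ by the
larger kernel $\Theta^{9/10}$ on the remaining edges. In the restricted integral one of these
edges has length at least $R/n$, so this gains a factor $(R/n)^{-2/5}$.

We have $\|\Theta^{9/10}(t,\cdot)\|_{\ell^3}\le C(1+|t|)^{-17/15}$, which is integrable in $t$.
Hence
\[
\|\Theta^{9/10}*G\|_3\le C\|G\|_1,\qquad\|\Theta^{9/10}*G\|_\infty\le C\|G\|_{3/2}.
\]
Integrate from the leaves towards the roots. We claim that each subtree, as a function of the
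position of its parent, is bounded in $\|\cdot\|_\infty$, and in $\|\cdot\|_3$ if it has no
defective vertex, at a cost of $C$ per vertex and $\|V\|_1$ per external vertex. At an external
vertex we multiply $V$ by bounded functions and use the first inequality. At an internal vertex
with three factors in $\ell^3$ we use H\"older's inequality and again the first one. Any other
internal vertex has two factors in $\ell^3$, and we use the second. Powers of $n$ are absorbed
in $C^{k+1}$.
\end{proof}

For small $\|V\|_1$ the cumulant series of $\Lambda(V)$ therefore converges absolutely. Its sum
is $\Lambda(V)$ by analytic continuation, since $\bE\exp(\zeta\int V\sigma)$ is entire in
$\zeta$. The second derivative of $\Lambda$ has the kernel
\begin{equation}\label{e:CV}
\mathcal C_V(z,z')=\sum_{k\ge0}\frac1{k!}\int\mathfrak c(z,z',z_1,\dots,z_k)\prod_iV(z_i)\,dz_i .
\end{equation}
Put $I(V,V')=\Lambda(V+V')-\Lambda(V)-\Lambda(V')$. Integrating $\mathcal C_{aV+bV'}$ over
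$a,b\in[0,1]$ gives
\begin{equation}\label{e:cross}
\Big|I(V,V')-\chi\iint p_{|t-t'|}(x-x')V(z)V'(z')\Big|
\le C(\|V\|_1+\|V'\|_1)\iint\Theta(z-z')|V(z)V'(z')|.
\end{equation}
For $V'=V$, Taylor's formula gives the same bound with $2\Lambda(V)$ in place of $I(V,V)$.

\section{The annealed interaction}\label{s:ann}

For a path $X$ let $V^X(t,x)=\beta\one\{X_t=x,\ 0\le t\le\bar T\}$, so that $\|V^X\|_1=\beta$.
The \emph{annealed measure} $\PP$ is the law of the walk started at $0$, reweighted by
$e^{\Lambda(V^X)}$ and normalised. For $J=[s,t]$ write $X(J)=X_t-X_s$ and $dJ=ds\,dt$. Singling
out the earliest and the latest point in each term of the cumulant series, we get
\[
\Lambda(V^X)=\int_{J\subset[0,\bar T]}\Phi_J\,dJ,\qquad
\Phi_J=\beta^2\,\mathcal C_{V^X\one_J}\big((s,X_s),(t,X_t)\big).
\]
The function $\Phi_J$ depends only on the jumps of $X$ in $J$. It is invariant under time
translations and lattice symmetries, and Lemma~\ref{lem:sum} gives
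\begin{equation}\label{e:Phi}
|\Phi_J|\le C_0\beta^2(1+|J|)^{-2}.
\end{equation}
We now split it into a part that is smooth in $X(J)$ and a small remainder. Set
$\ell_0=\beta^{-10}$ and $\ell_1=\beta^{-100}$. The \emph{ends} of $J$ are its initial and final
subintervals of length $\ell_0$.

\begin{proposition}\label{prop:split}
With $\ell=|J|$, one has
\[
\Phi_J=\chi\beta^2\,q_J\,g_\ell(X(J))\,\one_{\ell\ge\ell_1}+R_J ,
\]
where $q_J$ depends only on the jumps in the ends of $J$ and, uniformly over all paths,
\[
|q_J-1|\le C\beta,\qquad
|R_J|\le\mathcal R(\ell):=C(\beta^5+\beta^2\one_{\ell<\ell_1})(1+\ell)^{-2}.
\]
In particular, $\int_0^{\bar T}\ell\,\mathcal R(\ell)\,d\ell\le C\beta$.
\end{proposition}

\begin{proof}
By \eqref{e:Phi} we may assume $\ell\ge\ell_1$. Let $z=(s,X_s)$ and $z'=(t,X_t)$. In
\eqref{e:CV}, keep only the terms with $k\le2$ in which every $z_i$ is within distance
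$\sqrt{\ell_0}$ of $z$ or $z'$. By Lemma~\ref{lem:sum} the error is at most
$C(\beta^3+\beta\ell_0^{-1/5})\ell^{-2}\le C\beta^3\ell^{-2}$.

Let $G$ be a product of at most three variables $\sigma(\cdot)$ at such points near $z$, and $G'$
a similar product near $z'$. Let $f$ and $f'$ be their conditional expectations given
$\xi_{s+\ell_0}$ and $\xi_{t-\ell_0}$ respectively. In the graphical construction, each factor of
$G$ equals the value of $\sigma_{s+\ell_0}$ at the end of a stirring trajectory. This trajectory
is a simple random walk run for a time at most $\ell_0$, and the trajectories are independent of
$\xi_{s+\ell_0}$. Hence $f$ has degree at most three, $\sum_A|f(A)|\le C$, and
$\sum_y|f(\{y\})|\,|y-X_s|\le C\ell_0$. The same holds for $f'$ and $X_t$. By the Markov property,
\[
\bE\,GG'=\sum_{A,B}\chi^{|A|}f(A)\,p_{\ell-2\ell_0}(A,B)\,f'(B).
\]
The term $A=\emptyset$ is $\bE G\,\bE G'$. The terms with $|A|\ge2$ contribute $O(\ell^{-4})$, by
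\eqref{e:Lig} with $w=\one_B$. For $|A|=1$ we use \eqref{e:HK} and the smoothness of $g$. This gives
\[
\bE\,GG'=\bE G\,\bE G'+a\,g_\ell(X(J))+O(\ell_0\ell^{-5/2}),
\]
where $a$ is bounded and depends only on the positions of the two groups of points relative to
$z$ and $z'$ respectively.

Insert this into the formula expressing cumulants by moments. The terms of order zero cancel,
as they would for independent groups. So each retained cumulant equals
$a'g_\ell(X(J))+O(\ell_0\ell^{-5/2})$, with $a'$ of the same kind as $a$. After integration, the
retained part of \eqref{e:CV} equals
\begin{equation}\label{e:retained}
\chi\,q_J\,g_\ell(X(J))+O(\ell_0^3\ell^{-5/2}),
\end{equation}
where $q_J$ is determined by the jumps in the two ends and does not otherwise depend on $\ell$.
Since $\ell_0^3\ell_1^{-1/2}\le\beta^3$, the bound on $R_J$ follows. Finally, keep the two ends
fixed, join them by a path with $X(J)=0$, and send $\ell\to\infty$. By Lemma~\ref{lem:sum},
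\eqref{e:retained} differs from $\chi p_\ell(0)$ by at most $C\beta\ell^{-2}$. Hence
$|q_J-1|\le C\beta$.
\end{proof}

\section{Renormalisation of the diffusivity}\label{s:ren}

The aim of this section is the following statement, which holds for every $\gamma>0$.

\begin{proposition}\label{prop:IP}
Under $\PP$, the process $X^N_t=X_{Tt}/N$, $t\in[0,\bar t]$, converges in law for the uniform
norm to Brownian motion with generator $\Delta$.
\end{proposition}

We switch on the interactions $\Phi_J$ in order of increasing length and follow the diffusivity.
To avoid boundary terms, we work on a circle $\Sp$ of length $T^2$. The jumps of the free walk
form a Poisson process $\omega$ of unit intensity on $\Sp\times\{\pm e_1,\dots,\pm e_4\}$. For
$A\subset\Sp$, let $\cF_A$ be generated by the jumps in $A$, let $X(A)$ be their sum, and let
$Y(A)$ be its first coordinate.

An \emph{interaction of range $\ell\le\bar T$} is a family of $\cF_J$-measurable functions
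$\Psi_J$, indexed by arcs, that obey \eqref{e:Phi} and vanish for $|J|>\ell$. We write $\PP^\Psi$
for the Poisson law reweighted by $\exp\int\Psi_J\,dJ$. The choice
$\Psi_J=\Phi_J\one_{|J|\le\ell}$ defines $\PP^\ell$.

\subsection{Mixing estimates}

Put $\phi(x)=\min\{1,\beta^2(1+\log_+(1/x))\}\,e^{-x}$. The next proof combines a representation
by random intervals, as in \cite{MV}, with the swapping argument of \cite{vdB}.

\begin{lemma}\label{lem:mix}
Let $\Psi$ have range $\ell$, and let $A,A'$ be unions of at most $j$ arcs with
$\dist(A,A')\ge r$. For events $\Omega\in\cF_A$ of positive probability and $\Omega'\in\cF_{A'}$,
\[
|\PP^\Psi(\Omega'\,|\,\Omega)-\PP^\Psi(\Omega')|\le C_j\,\phi(r/\ell).
\]
\end{lemma}

\begin{proof}
Adding constants to $\Psi$, we may assume $0\le\Psi_J\le2C_0\beta^2(1+|J|)^{-2}$. Given $\omega$,
let $\mathcal B$ be a Poisson process of open arcs, called \emph{bonds}, with intensity
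$\Psi_J\,dJ$. With respect to independent Poisson processes of unit intensity, the pair
$(\omega,\mathcal B)$ has a density proportional to $\prod_{J\in\mathcal B}\Psi_J(\omega)$.

Take two independent copies of this pair. There are at most $2j$ gaps leading from $A$ to $A'$,
each of length at least $r$. Suppose that each of them contains a point not covered by the bonds
of either copy. Cut $\Sp$ at such points, chosen as a function of the union of the two bond sets.
On those resulting arcs that meet $A'$, exchange all jumps and bonds between the copies. This
involution preserves the joint law, fixes both copies on $A$, and swaps them on $A'$. The
difference in the lemma is therefore at most the supremum, over both jump configurations, of the
conditional probability that some gap is completely covered.

Given the jumps, the bonds are dominated by a Poisson process of intensity
$\eps(1+|J|)^{-2}\one_{|J|\le\ell}\,dJ$ with $\eps=4C_0\beta^2$. For that process, the
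probability that two points at distance $w\le\ell$ are both uncovered is at most
$(\ell/w)^\eps$ times the product of the two probabilities. By the second moment inequality, an
arc of length $r\le\ell$ has an uncovered point with probability at least
\[
\Big(r^{-2}\int_0^r\!\!\int_0^r\Big(\frac{\ell}{|u-v|}\Big)^\eps du\,dv\Big)^{-1}
\ge1-\eps\big(2+\log(\ell/r)\big).
\]
An arc of length $r>\ell$ contains at least $\max\{1,r/3\ell\}$ arcs of length $\ell$ at mutual
distance at least $\ell$. These are covered independently, each with probability at most $2\eps$.
\end{proof}

We record two consequences. First, $G\mapsto\EE^\Psi[G|\cF_A]-\EE^\Psi G$ has norm at most
$C\phi$ on $L^\infty(\cF_{A'})$. By symmetry and duality the same holds on $L^1$, and by
interpolation on all intermediate spaces. A joint cumulant is a polynomial in moments that
vanishes when its arguments form two independent groups. So if $G_1,\dots,G_j$ each depend on
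at most two arcs and split into two groups at distance $r$, then
\begin{equation}\label{e:cumdecay}
|\EE^\Psi_c(G_1,\dots,G_j)|\le C_j\,\phi(r/\ell)\prod_i\|G_i\|_{L^j}.
\end{equation}
We will apply this after cutting arcs into \emph{pieces} of length $\ell$ and a remainder. Any
$j$ pieces spread over a distance $n\ell$ split into two groups at distance at least
$(n/j-2)\ell$. Hence \eqref{e:cumdecay} is exponentially summable over the positions of all
pieces but one.

Second, let $\Psi,\Psi'$ have range $\ell$, let $A$ be an arc and let $\Omega\in\cF_A$. Along the
segment from $\Psi$ to $\Psi'$, the derivative of $\log\PP(\Omega)$ is
$\int(\EE[\Psi'_J-\Psi_J|\Omega]-\EE[\Psi'_J-\Psi_J])\,dJ$. Therefore
\begin{equation}\label{e:compare}
\Big|\log\frac{\PP^{\Psi'}(\Omega)}{\PP^\Psi(\Omega)}\Big|
\le C\int\|\Psi'_J-\Psi_J\|_\infty\,e^{-\dist(J,A)/\ell}\,dJ .
\end{equation}
Applying this to one dyadic range of lengths at a time, we see that truncating an interaction
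from range $\ell'$ to range $\ell$ changes $\log\PP^\Psi(\Omega)$ by at most
\begin{equation}\label{e:truncate}
C\beta^2\big(|A|/\ell+\log(2\ell'/\ell)\big).
\end{equation}

\subsection{Moment bounds}

Under $\PP^\ell$, increments are centred and distinct coordinates are uncorrelated, by symmetry.
Define
\[
\kappa(\ell)=\frac{\EE^\ell\,Y(\Sp)^2}{2|\Sp|},\qquad
b_j(\ell)=\sup_{|J|\le\ell}\|Y(J)\|_{L^j(\PP^\ell)}.
\]
Then $\kappa(0)=1$ and, by rotation invariance, for almost every $\ell$,
\begin{equation}\label{e:flow}
2\kappa'(\ell)=\Cov^\ell\big(Y(\Sp)^2,\Phi_{[0,\ell]}\big).
\end{equation}
The covariance of $Y(\Sp)^2$ with $G$ equals the cumulant of $Y(\Sp),Y(\Sp),G$. For
$\cF_{[0,\ell]}$-measurable $G$, \eqref{e:cumdecay} thus gives
\begin{equation}\label{e:cov}
|\Cov^\ell(Y(\Sp)^2,G)|\le C\,b_3(\ell)^2\,\|G\|_{L^3}.
\end{equation}

\begin{lemma}\label{lem:moments}
We have $\kappa(1)\to1$ and, for $1\le\ell\le\bar T$ and every fixed $j$,
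\begin{equation}\label{e:moments}
b_j(\ell)^2\le C_j\,\kappa(\ell)\,\ell,\qquad|\ell\kappa'(\ell)|\le C\beta^2\kappa(\ell).
\end{equation}
If $\ell=\ell_N\to\infty$, then under $\PP^\ell$ the variables $X(\ell J)/\sqrt{\kappa(\ell)\ell}$,
indexed by bounded intervals $J\subset\R$, converge jointly in law and in all moments to the
increments of Brownian motion with generator $\Delta$.
\end{lemma}

\begin{proof}
Let $j\ge4$ be even and $b=b_j$. By rotation invariance, $\Cov^\ell(Y(J),Y(\Sp))=2\kappa(\ell)|J|$.
By \eqref{e:cumdecay}, increments over disjoint arcs have covariance $O(b(\ell)^2)$. Thus
\begin{equation}\label{e:var}
\Cov^\ell(Y(J),Y(J'))=2\kappa(\ell)|J\cap J'|+O(b(\ell)^2).
\end{equation}
Moreover, for $K\ge1$, cumulants of order $i\le j$ of increments over arcs of length at most
$K\ell$ are $O(Kb(\ell)^i)$. Expressing moments by cumulants, we get
\begin{equation}\label{e:Ros}
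\EE^\ell\,Y(J)^j\le C_j\big(\kappa(\ell)K\ell\big)^{j/2}+C_jK^{j/2-1}b(\ell)^j,\qquad|J|\le K\ell .
\end{equation}

Fix $K=8C_j$ and then a large constant $A\ge K$. We show by induction that
$b(\ell)^j\le A(\kappa(\ell)\ell)^{j/2}$ for $\ell\ge1$. For $\ell\le K$, regard the interaction
as having range $K$. By \eqref{e:compare}, its density with respect to the Poisson law on arcs of
length $K$ tends to one uniformly. The argument for \eqref{e:cov} then gives
$\kappa(\ell)=1+O(\beta^2)$, and the claim follows for $1\le\ell\le K$.

Assume the claim for $\ell$. By \eqref{e:truncate}, the measures $\PP^{\ell'}$ with
$\ell\le\ell'\le K\ell$ have density $1+o(1)$ with respect to $\PP^\ell$ on arcs of length
$K\ell$. Hence $b(\ell')\le2Kb(\ell)$, and \eqref{e:Phi}, \eqref{e:flow} and \eqref{e:cov} give
$\kappa(K\ell)=(1+o(1))\kappa(\ell)$. Both errors are uniform in $\ell$. By \eqref{e:Ros},
\[
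b(K\ell)^j\le2C_j(1+A/K)\big(\kappa(K\ell)K\ell\big)^{j/2}\le A\big(\kappa(K\ell)K\ell\big)^{j/2}.
\]
This proves the first bound in \eqref{e:moments}. The second follows from \eqref{e:flow} and
\eqref{e:cov}.

For the last statement take $K=\min\{\ell,1/\beta\}\to\infty$. Then $\kappa(\ell/K)\sim\kappa(\ell)$,
and by \eqref{e:truncate} we may replace $\PP^\ell$ by $\PP^{\ell/K}$. Under that measure the
normalised covariances converge by \eqref{e:var}, and the normalised cumulants of order $i\ge3$
are $O(K^{1-i/2})$.
\end{proof}

\subsection{The flow}

\begin{lemma}\label{lem:kappa}
We have $\kappa(\bar T)\sim1/M$.
\end{lemma}

\begin{proof}
By \eqref{e:moments}, $\kappa(\ell_1)\to1$. Let $\ell\ge\ell_1$ and assume
$\kappa=\kappa(\ell)\le2$. With $G=\exp(-|X([0,\ell])|^2/4\ell)-1$, $q=q_{[0,\ell]}$ and
$R=R_{[0,\ell]}$, Proposition~\ref{prop:split} reads
\[
\Phi_{[0,\ell]}=\frac{\chi\beta^2}{16\pi^2\ell^2}\big(G+(q-1)G+q\big)+R .
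\]
We estimate the covariance of each term with $Y(\Sp)^2$. Since $\|G\|_{L^3}\le C\kappa$,
\eqref{e:cov} gives $O(\beta\kappa^2\ell)$ for $(q-1)G$ and $O(\beta^5\kappa/\ell)$ for $R$.

For $G$, replacing $Y(\Sp)$ by $Y([-n\ell,n\ell])$ causes an error $O(e^{-cn}\kappa^2\ell)$. As a
function of the normalised increment $x$, the variable $G/\kappa$ equals
$(e^{-\kappa|x|^2/4}-1)/\kappa$. This is jointly continuous in $x$ and $\kappa\in[0,2]$, and grows
at most quadratically. So Lemma~\ref{lem:moments} applies along every sequence of $\ell$ for which
$\kappa$ converges. For a Gaussian vector $x$ with covariance $2\,\mathrm{Id}_4$ one has
$\Cov(x_1^2,e^{-\kappa|x|^2/4})=-2\kappa(1+\kappa)^{-3}$. Consequently, uniformly in $\ell$,
\[
\Cov^\ell(Y(\Sp)^2,G)=-(2+o(1))\,\kappa^2(1+\kappa)^{-3}\ell .
\]

For $q$, let $A$ be the $\beta^4\ell$-neighbourhood of the ends of $[0,\ell]$, and write
$Y(\Sp)=Y(A)+Y(A^c)$. By \eqref{e:truncate} and \eqref{e:moments} at scale $\beta^4\ell\ge\ell_0$,
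we have $\|Y(A)\|_{L^3}\le C\beta^2\sqrt{\kappa\ell}$. Expand the cumulant of $Y(\Sp),Y(\Sp),q-1$
and use \eqref{e:cumdecay}. The terms containing $Y(A)$ sum to $O(\beta^3\kappa\ell)$. In the
other terms, $q$ is at distance at least $\beta^4\ell$ from both increments, so they sum to
$O(\phi(\beta^4)\beta\kappa\ell)=O(\beta^{5/2}\kappa\ell)$.

Inserting these estimates into \eqref{e:flow}, we find that $y=1/\kappa$ satisfies
\[
\frac{dy}{d\log\ell}=(1+o(1))\,\frac{\chi\beta^2}{16\pi^2}\,(1+\kappa)^{-3}+O(\beta^{9/2})\,y .
\]
Since $\beta^{9/2}\log T\to0$, the last term only contributes an integrating factor $1+o(1)$. In
particular $\kappa$ never reaches $2$, and $y(\ell)\ge c\beta^2\log(\ell/\ell_1)$. It follows that
$\kappa\to0$ uniformly on $\{\log\ell\ge\beta^{-3}\}$. This is all but a vanishing fraction of the
range of $\log\ell$, so $y(\bar T)\sim\chi\beta^2\log T/16\pi^2\sim M$.
\end{proof}

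\begin{proof}[Proof of Proposition~\ref{prop:IP}]
The measure $\PP$ is the marginal on $[0,\bar T]$ of the measure obtained from $\PP^{\bar T}$ by
deleting the interactions of all arcs containing $0$ or $\bar T$. Fix $\delta>0$. Let
$A\subset[0,\bar T]$ be an interval with $|A|\ge1$, at distance at least $\delta|A|$ from $0$ and
$\bar T$. We pass from $\PP$ to $\PP^{|A|}$ by truncating the range to $\beta|A|$, restoring the
deleted arcs, and increasing the range to $|A|$. By \eqref{e:compare}, the middle step costs
$C\beta^2e^{-\delta/\beta}\log T$. Together with \eqref{e:truncate} this gives
\begin{equation}\label{e:bulk}
\big|\log\big(\PP(\Omega)/\PP^{|A|}(\Omega)\big)\big|\le C\beta+C\beta^2\log(\bar T/|A|),
\qquad\Omega\in\cF_A .
\end{equation}
Take $A=[\delta\bar T,(1-\delta)\bar T]$. Lemmas~\ref{lem:moments} and~\ref{lem:kappa} show that
the increments of $X^N$ inside $(0,\bar t)$ converge jointly to Brownian increments.

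It remains to prove tightness. By \eqref{e:moments} and Lemma~\ref{lem:kappa},
$\kappa(\ell)\le CM^{-1}(\bar T/\ell)^{C\beta^2}$. Hence \eqref{e:bulk} gives
$\|X(A)\|_{L^8(\PP)}\le CN(|A|/T)^{1/3}$ for intervals as above. On any interval of unit length,
the density of $\PP$ with respect to the Poisson law is at most $T^{C\beta^2}$, by
\eqref{e:compare} and \eqref{e:truncate}. So the number of jumps there has $L^8$ norm $T^{o(1)}$.
Every subinterval of $[0,\bar T]$ can be partitioned into intervals as above with $\delta=1$,
boundedly many of each dyadic size, and boundedly many intervals of length at most one. Therefore
\[
\|X_t-X_s\|_{L^8(\PP)}\le CN(|t-s|/T)^{1/3},\qquad|t-s|\ge1 .
\]
Kolmogorov's criterion applies to the interpolation of $X$ between integer times. The largest
number of jumps in a unit interval has $L^8$ norm at most $T^{1/8+o(1)}=o(N)$, so this suffices.
\end{proof}

\section{Bounds on second moments}\label{s:second}

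In this section $X$ and $X'$ are independent paths on $[-N^2,\bar T]$. Each starts at the origin,
moves as a free walk until time $0$, and then makes independent increments with law $\PP$. The
first segment only serves to spread out $X_0$ and $X'_0$. We write $\EE$ for the expectation and
$\cF_t$ for the joint filtration.

\begin{proposition}\label{prop:UI}
If $\gamma<\sqrt2$, there is $\mathsf p>1$ such that
$\limsup_N\EE\exp\big(\mathsf p\,I(V^X,V^{X'})\big)<\infty$.
\end{proposition}

Proposition~\ref{prop:IP} says nothing about small distances. What we need is that $X-X'$ is no
more concentrated than its Brownian limit, at many times and on many scales at once. This will
follow from an upper bound on the curvature of the interaction, in the spirit of the
Mermin--Wagner argument.

\subsection{Second differences}

Let $H=\int_{J\subset[0,\bar T]}(\Phi_J-R_J)\,dJ$, viewed as a function of the jumps $\omega$ of one
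path. For a jump $y$, write $\nabla_yH=H(\omega+y)-H(\omega)$.

\begin{lemma}\label{lem:diff}
Let $y,y'$ be jumps along the same coordinate axis at times $u,u'$. Then $|\nabla_yH|\le1$ and
$|e^{-\nabla_y\nabla_{y'}H}-1|\le k(u,u')$. Here $k$ is deterministic, symmetric, zero unless
$u,u'\ge0$, and satisfies, uniformly in $u$ and $\tau\ge3$,
\[
2\int_{|u'-u|\le\tau}k(u,u')\,du'\le1+(1+C\beta)\frac{\chi\beta^2\log\tau}{16\pi^2}.
\]
\end{lemma}

\begin{proof}
Only intervals $J\ni u,u'$ of length $\ell\ge\ell_1$ contribute to the second difference. If
neither time lies in an end of $J$, then $q_J$ is unchanged, and the contribution is at most
\[
\chi\beta^2q_J\sup|\partial_1^2g_\ell|\le(1+C\beta)\,\chi\beta^2/(32\pi^2\ell^3).
\]
It is at most $C\beta^2\ell^{-5/2}$ if exactly one time lies in an end, and at most
$C\beta^2\ell^{-2}$ if both do. For given $u$ and $\ell$, the sets of pairs $(J,u')$ with
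$|u'-u|\le\tau$ in these three cases have measure at most $\ell\min\{\ell,2\tau\}$, $4\ell_0\ell$
and $4\ell_0^2$. Integrating over $\ell\ge\ell_1$, the first case gives the logarithmic term up
to $O(\beta^2)$, and the other two give $o(1)$. The same distinction shows that $|\nabla_yH|$, and
hence $|\nabla_y\nabla_{y'}H|$, is at most
$C\beta^2\int_{\ell_1}^\infty(\ell^{-3/2}+\ell_0\ell^{-2})\,d\ell\le\beta$. Passing to the
exponential therefore costs a factor $1+O(\beta)$.
\end{proof}

\subsection{Comparison with Brownian motion}

For a large constant $C_1$ put
\[
M_\tau=C_1+(1+C_1\beta^{1/4})\frac{\chi\beta^2\log\tau}{16\pi^2},\qquad
\mu(u)=C_1\one_{u<0}+M_\tau\one_{u\ge0}.
\]
Recall that $D$ has generator $2\Delta$. From now on $D_0=0$.

\begin{proposition}\label{prop:Gauss}
Let $t_0\in\{-N^2\}\cup[0,\bar T]$, $3\le\tau\le2\bar T$ and $1\le n\le\beta^{-6}$. For $i\le n$
let $t_i,s_i\in[0,\bar T]$ and $a_i$ satisfy
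\[
r_i:=t_i\vee s_i\in[t_0,t_0+\tau],\qquad a_i\ge|t_i-s_i|\vee n^2\log\tau .
\]
Then, with $\theta(r)=\int_{t_0}^r\mu(u)^{-1}du$,
\[
\EE\Big[\prod_ie^{-|X_{t_i}-X'_{s_i}|^2/4a_i}\,\Big|\,\cF_{t_0}\Big]
\le Ce^{Cn(\beta^{1/2}+M_\tau^{-1/2})}\,E\prod_ie^{-|D_{\theta(r_i)}|^2/4a_i}.
\]
\end{proposition}

\begin{proof}
We condition on $\cF_{t_0}$ throughout. Put
\[
W_i=\frac{X_{t_i}-X'_{s_i}}{\sqrt{2a_i}},\qquad
\alpha=\sum_i\frac1{2a_i}\le\frac1{2n\log\tau},
\]
so that the product to be estimated is $e^{-|W|^2/2}$. Cut $[t_0,\max_ir_i]$ at $0$ and at all
$t_i,s_i$ into at most $2n+1$ \emph{blocks}. For $u$ in this interval define vectors in $\R^n$ by
\[
v_{u,1}=\big(\one_{u\le t_i}/\sqrt{2a_i}\big)_i,\qquad v_{u,2}=\big(\one_{u\le s_i}/\sqrt{2a_i}\big)_i .
\]
They have squared norm at most $\alpha$ and are constant on blocks. For a function $h$ on the
interval let $\mathsf Ah=\int h(u)(v_{u,1}+v_{u,2})\,du$, and let $\|h\|$ be its $L^2$ norm. Set
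$\Gamma=\mathsf A\mu^{-1}\mathsf A^*$. Its diagonal entries are at most $2\tau$, so by Hadamard's
inequality
\begin{equation}\label{e:logdet}
\alpha\log\det(1+\Gamma)\le1 .
\end{equation}

\emph{Step 1: the remainder.} We have no bound on the curvature of $R$. Following an idea of
\cite{ISV}, we represent it by sparse bonds and later modify the paths only outside them.

For a block of length $\mathsf b$ let $\mathsf n=\beta^{-1/2}\log(e+\mathsf b)\le C\beta^{-9/2}$.
Delete $R_J$ for all $J$ that meet the block and have $|J|>\mathsf b/\mathsf n$. This changes the
energy of a path by at most
\[
\int_{\mathsf b/\mathsf n}^{\bar T}(\ell+\mathsf b)\mathcal R(\ell)\,d\ell
\le C\beta+C\mathsf n\big(\beta^5+\beta^2\one_{\mathsf b<\mathsf n\ell_1}\big)\le C\beta^{1/2}.
\]
Doing so for all blocks and both paths changes the conditional density by a factor at most
$e^{Cn\beta^{1/2}}$. Let $\mathcal Z_\lambda$, $0\le\lambda\le1$, be the expectation of
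$e^{-\lambda|W|^2/2}$ under the modified law. We will prove that
\begin{equation}\label{e:goal}
\mathcal Z_1\le C\det(1+\Gamma)^{-2}.
\end{equation}
We may assume $\mathcal Z_1\ge\det(1+\Gamma)^{-2}$, so that $\mathcal Z_\lambda^{-\alpha}\le e^2$ by
\eqref{e:logdet}.

Let $\QQ$ denote expectation under the modified law tilted by $e^{-\lambda|W|^2/2}$. Given the two
paths, add for each of them a Poisson process of bonds with intensity
$(R_J+\mathcal R(|J|))\,dJ$ on the intervals that were not deleted. Given the bonds, the jumps
$\omega$ of the two paths after $t_0$ then have a density proportional to $e^{\mathcal H}\Pi$, where
\[
\mathcal H=H(X)+H(X')-\lambda|W|^2/2
\]
and $\Pi$ depends only on the jumps covered by bonds.

Call a block \emph{bad} if more than a fraction $\beta^{1/4}$ of it is covered. Given the paths, the
bonds meeting a block have lengths at most $\mathsf b/\mathsf n$, and their total length has mean at
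most $C\beta\mathsf b$. The exponential Chebyshev inequality with parameter $\mathsf n/\mathsf b$
bounds the probability of being bad by
$e^{-\mathsf n(\beta^{1/4}-C\beta)}\le(e+\mathsf b)^{-\beta^{-1/4}/2}$. As $n\le\beta^{-6}$, the
total length of the bad blocks has $\QQ$-mean at most one.

Now let $h$ be deterministic and constant on blocks. Let $\tilde h$ agree with $h$ on good blocks
and vanish on bad ones. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e:bad}
\QQ|\mathsf A(h-\tilde h)|^2\le4\alpha\|h\|^2 .
\end{equation}
Let $\hat h$ vanish on the bonds, be constant on the uncovered part of each block, and have the same
block integrals as $\tilde h$. Then $|\hat h|\le(1-\beta^{1/4})^{-1}|h|$.

\emph{Step 2: integration by parts.} Fix a coordinate vector $\mathbf e$ and let
$W^{\mathbf e}=(W_i\cdot\mathbf e)_i\in\R^n$. For $\epsilon=\pm1$, let $y=(u,j,\epsilon)$ denote a
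jump at time $u$, of $X$ by $\epsilon\mathbf e$ if $j=1$, and of $X'$ by $-\epsilon\mathbf e$ if
$j=2$. Adding $y$ changes $W^{\mathbf e}$ by $\epsilon v_{u,j}$. Let $dy$ stand for integration over
$u$ and summation over $j$ and $\epsilon$. Put
\[
G(y)=\tfrac12\epsilon\,\hat h(u),\qquad
\Sigma=\sum_{y\in\omega}G(y)\,e^{\mathcal H(\omega-y)-\mathcal H(\omega)}.
\]
Mecke's formula \cite[Thm~4.1]{LP} states that $E\sum_{y\in\omega}f(y,\omega)=E\int f(y,\omega+y)\,dy$
under the Poisson law. Since $\Pi$ is not affected by jumps in the support of $G$, it gives
$\QQ[f\Sigma]=\QQ\int G(y)f(\omega+y)\,dy$. Note that $\int G\,dy=0$. We take first
$f=c\cdot W^{\mathbf e}$ with $c\in\R^n$, and then $f=\Sigma$, using Mecke's formula a second time:
\begin{align}
\QQ\big[(c\cdot W^{\mathbf e})\Sigma\big]&=\QQ\,[c\cdot\mathsf A\tilde h],\label{e:ibp1}\\
\QQ\,\Sigma^2&=\QQ\Big[\int G(y)^2e^{-\nabla_y\mathcal H}dy
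+\iint G(y)G(y')e^{-\nabla_y\nabla_{y'}\mathcal H}dy\,dy'\Big].\label{e:ibp2}
\end{align}
The same computation with $|G|$ in place of $G$, and the bounds below, show that all terms are
integrable.

\emph{Step 3: bounding \eqref{e:ibp2}.} We have
$e^{-\nabla_y\mathcal H}\le Ce^{\lambda\sqrt\alpha|W|}\le Ce^{\alpha\lambda|W|^2/2}$. By Jensen's
inequality its mean is at most $C\mathcal Z_\lambda^{-\alpha}\le C$. The first term in
\eqref{e:ibp2} is thus at most $C\|h\|^2$. In the second term we write
\[
e^{-\nabla_y\nabla_{y'}\mathcal H}
=e^{\lambda\epsilon\epsilon'v_{u,j}\cdot v_{u',j'}}
\big(1+\one_{j=j'}(e^{-\nabla_y\nabla_{y'}H}-1)\big).
\]
The part containing $H$ is at most $2e^\alpha\iint|\hat h(u)\hat h(u')|k(u,u')$. By
Lemma~\ref{lem:diff}, Schur's test and $e^\alpha\log\tau\le1+\log\tau$, this is at most
\[
C\|h\|^2+(1+C\beta^{1/4})\frac{\chi\beta^2\log\tau}{16\pi^2}\int_{u\ge0}h^2 .
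\]
In the remaining part we sum over the signs. With $\eta(t)=\int_{u\le t}\tilde h(u)\,du$, it equals
\[
\sum_{j,j'}\iint\tilde h(u)\tilde h(u')\sinh(\lambda v_{u,j}\cdot v_{u',j'})
=\sum_{m\text{ odd}}\frac{\lambda^m}{m!}\sum_{i_1,\dots,i_m}
\frac{\big(\eta(\min_lt_{i_l})+\eta(\min_ls_{i_l})\big)^2}{\prod_l2a_{i_l}}.
\]
The term $m=1$ is $\lambda|\mathsf A\tilde h|^2$. Since $|t_i-s_i|\le a_i$, we have
$(\eta(t_i)-\eta(s_i))^2\le a_i\|h\|^2$, and so
\[
\eta(t_i)^2+\eta(s_i)^2\le a_i\big((\mathsf A\tilde h)_i^2+\|h\|^2\big).
\]
The inner sum is therefore at most $m\alpha^{m-1}(|\mathsf A\tilde h|^2+n\|h\|^2)$, and the whole
series is at most $\lambda(1+\alpha)|\mathsf A\tilde h|^2+\|h\|^2$. None of the constants in this
step depends on $C_1$. Using \eqref{e:bad} and choosing $C_1$ large, we conclude that
\begin{equation}\label{e:Fisher}
\QQ\,\Sigma^2\le\lambda(1+\alpha)^2|\mathsf Ah|^2+\int(\mu-1)h^2 .
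\end{equation}

\emph{Step 4: conclusion.} Use $f^2\ge2f\Sigma-\Sigma^2$ with $f=c\cdot W^{\mathbf e}$. By
\eqref{e:bad}, \eqref{e:ibp1} and \eqref{e:Fisher},
\[
\QQ(c\cdot W^{\mathbf e})^2\ge2c\cdot\mathsf Ah-\lambda(1+\alpha)^2|\mathsf Ah|^2-\int\mu h^2-4\alpha|c|^2 .
\]
The maximising $h$ lies in the range of $\mu^{-1}\mathsf A^*$, so it is constant on blocks. It
yields the Cram\'er--Rao inequality
\[
\QQ(c\cdot W^{\mathbf e})^2\ge(1+\alpha)^{-2}\,c\cdot\Gamma(1+\lambda\Gamma)^{-1}c-4\alpha|c|^2 .
\]
Sum over an orthonormal basis of vectors $c$ and over the four coordinates:
\[
-\frac{d}{d\lambda}\log\mathcal Z_\lambda=\tfrac12\QQ|W|^2
\ge2(1+\alpha)^{-2}\frac d{d\lambda}\log\det(1+\lambda\Gamma)-8\alpha n .
\]
Integrating over $\lambda\in[0,1]$ and using \eqref{e:logdet} proves \eqref{e:goal}.

Finally, let $\Gamma'$ be defined like $\Gamma$, with $t_i$ and $s_i$ both replaced by $r_i$. It is
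the covariance matrix of one coordinate of $(D_{\theta(r_i)}/\sqrt{2a_i})_i$. The Brownian
expectation in the proposition therefore equals $\det(1+\Gamma')^{-2}$. This replacement changes each
of the $n$ rows of $\mathsf B=\mathsf A\mu^{-1/2}$ by at most $M_\tau^{-1/2}$ in norm. The function
$\log\det(1+\mathsf B\mathsf B^*)$ is $1$-Lipschitz for the trace norm, since its gradient
$2(1+\mathsf B\mathsf B^*)^{-1}\mathsf B$ has operator norm at most one. The two determinants thus
differ by a factor at most $\exp(nM_\tau^{-1/2})$.
\end{proof}

\subsection{Finishing the proof of Proposition~\ref{prop:UI}}

We first bound the interaction by a mixture of Gaussians. For a measure $\nu$ on
$\{(w,a):w\ge0,\ a\ge1+w\}$, define the adapted process
\[
\mathcal I_\nu(r)=\int_{w\le r}\Big(e^{-|X_r-X'_{r-w}|^2/4a}+e^{-|X_{r-w}-X'_r|^2/4a}\Big)\nu(dw,da)
\]
and put $I_\nu=\int_0^{\bar T}\mathcal I_\nu(r)\,dr$. For $b\in\{2,5/2\}$ we have
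$\Theta(w,x)^{b/2}\le C\int_{1+w}^\infty a^{-b-1}e^{-|x|^2/4a}da$. We also have
$g_{1+w}(x)\le C\int_{1+w}^{2(1+w)}a^{-3}e^{-|x|^2/4a}da$. Let $a_0=\beta^{-15}$. By \eqref{e:cross}
and \eqref{e:HK}, $I(V^X,V^{X'})\le I_{\nu_1}+I_{\nu_2}$, where
\begin{align*}
\nu_1&=C\beta^2\one_{a\le2a_0}\,a^{-3}\,dw\,da,\\
\nu_2&=\chi\beta^2\one_{a\ge a_0}\big((4\pi a)^{-2}\delta_{1+w}(da)+C\beta a^{-3}da\big)\,dw .
\end{align*}
For either measure set
\[
\mathsf m_n(t_0)=\frac1{n!}\operatorname*{ess\,sup}
\EE\Big[\Big(\int_{t_0\vee0}^{\bar T}\mathcal I_\nu(r)\,dr\Big)^n\,\Big|\,\cF_{t_0}\Big],
\qquad\mathsf m_n^\star=\sup_{t_0\ge0}\mathsf m_n(t_0).
\]
As in Khas'minskii's lemma \cite{Kha}, ordering the times and conditioning at the $n$-th one gives
\begin{equation}\label{e:Kha}
\mathsf m_{n+k}(t_0)\le\mathsf m_n(t_0)\,\mathsf m_k^\star .
\end{equation}

\emph{The measure $\nu_1$.} Apply Proposition~\ref{prop:Gauss} with $n=1$ and $\tau=r-t_0+3$, after
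increasing $a$ to $a\log\tau$. Since $M_\tau\le C\log\tau$, each Gaussian in $\mathcal I_{\nu_1}(r)$
has conditional mean at most $C\min\{1,a^2\tau^{-2}\log^4\tau\}$. The integral of this over $r$ is
at most $Ca\log^4(2+a)$. Hence
\[
\mathsf m_1^\star\le C\beta^2\int_1^{2a_0}\log^4(2+a)\,\frac{da}a\le C\beta^2\log^5(1/\beta)\to0 .
\]
By \eqref{e:Kha}, $\EE e^{\lambda I_{\nu_1}}\to1$ for every fixed $\lambda>0$.

\emph{The measure $\nu_2$.} Let $K=\lceil\beta^{-5}\rceil$ and $\tau=2\bar T$. Then
$K^2\log\tau\le a_0$ and $M_\tau\sim M$, so Proposition~\ref{prop:Gauss} applies to all moments of
order $n\le K$. Moreover,
\[
2\int e^{-|x|^2/4a}\nu_2(dw,da)\le(1+C\beta)\frac{\chi\beta^2}{2\pi^2}\big(|x|^{-2}\wedge1\big).
\]
Change variables by $dr=M_\tau\,d\theta$ and recall that $\chi\beta^2M=2\pi^2\gamma^2$. For $n\le K$
we obtain
\[
\mathsf m_n(t_0)\le C\Big(\frac{\gamma^2}2+o(1)\Big)^n
E\exp\Big(2\int_{\theta_0}^{\theta_0+CN^2}\big(|D_s|^{-2}\wedge1\big)\,ds\Big).
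\]
Here $\theta_0=N^2/C_1$ if $t_0=-N^2$, and $\theta_0=0$ if $t_0\ge0$. By \eqref{e:Hardy}, the
expectation is bounded in the first case. In the second it is at most $CN$, as one sees by applying
\eqref{e:Hardy} from time one onwards.

Choose $\mathsf p>1$ and $\vartheta$ with $\gamma^2/2<\vartheta<\mathsf p^{-2}$. Then
$\mathsf m_n(-N^2)\le C\vartheta^n$ for $n\le K$. Since $K/\log N\to\infty$, we also have
$\mathsf m_K^\star\le\vartheta^K$. By \eqref{e:Kha}, $\mathsf m_n(-N^2)\le C\vartheta^n$ for all $n$,
so $\EE\exp(\mathsf p^2I_{\nu_2})\le C$. H\"older's inequality completes the proof.\qed

\section{Identification of the limit}\label{s:id}

For a test functional $f$ define
\[
Z^N(f)=\frac{N^{-4}}{\mathcal S(\bar T)}\sum_x
E_x\Big[f(X^N)\exp\Big(-\beta\int_0^{\bar T}\xi_s(X_s)\,ds\Big)\Big].
\]
By the Feynman--Kac formula, $\mathcal U^N_{\bar t}(\psi)=Z^N(f)$ for
$f(B)=u_0(B_0)\psi(B_{\bar t})$. Parts (a) and (c) of Theorem~\ref{thm:main} are thus special cases
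of the following result.

\begin{theorem}\label{thm:paths}
If $\gamma<\sqrt2$, any finite collection of variables $Z^N(f)$ and $F^N(\varphi)$, possibly with
different values of $\bar t$, converges in law and in second moments to the corresponding collection
$Z(f)$, $F(\varphi)$. If $\gamma>\gamma_\star$, then $Z^N(f)\to0$ in probability.
\end{theorem}

Let $V^\varphi(t,x)=\beta\gamma^{-1}N^{-4}\varphi(t/T,x/N)$, so that $F^N(\varphi)=\int V^\varphi\sigma$
and $\|V^\varphi\|_1=O(\beta)$. Put $\mathcal E^N(\varphi)=\exp(F^N(\varphi)-\Lambda(V^\varphi))$ and
$\WW^N=N^{-4}\sum_x\PP(x+X\in\cdot)$. By Fubini's theorem,
\begin{equation}\label{e:ZN}
\begin{split}
\bE\,Z^N(f)\mathcal E^N(\varphi)&=\int f(X^N)\,e^{I(V^X,V^\varphi)}\,\WW^N(dX),\\
\bE\,Z^N(f)^2&=\iint f(X^N)f(X'^N)\,e^{I(V^X,V^{X'})}\,\WW^N(dX)\,\WW^N(dX').
\end{split}
\end{equation}

\begin{lemma}\label{lem:limits}
For every $\gamma>0$ we have $\Lambda(V^\varphi)\to\frac12\langle\varphi,\varphi\rangle$, and
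$I(V^X,V^\varphi)$ is bounded uniformly in $X$ and $N$. If $X^N\to B$ and $X'^N\to B'$ uniformly,
where $B,B'$ are continuous and $B_t\ne B'_t$ for all $t$, then
\[
I(V^X,V^\varphi)\to\gamma\langle\delta_B,\varphi\rangle,\qquad
I(V^X,V^{X'})\to\gamma^2\langle\delta_B,\delta_{B'}\rangle .
\]
\end{lemma}

\begin{proof}
For each of these potentials let $\mu_t=\beta^{-1}\sum_xV(Tt,x)\delta_{x/N}$. The main term in
\eqref{e:cross} equals
\[
2\pi^2\gamma^2\int dt\int_\R dr\iint N^4p_{N^2|r|}\big(N(x-y)\big)\,\mu_t(dx)\,\mu'_{t+r/M}(dy).
\]
The inner double integral is at most $C(1\wedge r^{-2})$. For $V'=V^\varphi$ this holds because
$\varphi$ is bounded with compact support. For two paths it holds because $|x-y|$ is bounded below
when $|r|\le1$. Since $M\to\infty$, the inner integral converges for almost every $(t,r)$ to the
corresponding equal-time integral of $g_{|r|}(x-y)$. Finally,
$\int_\R g_{|r|}(x)\,dr=(2\pi^2|x|^2)^{-1}$, which gives the stated limits.

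The error in \eqref{e:cross} is $O(\beta)$ times the same expression with $\Theta$ in place of $p$.
For two paths this expression is bounded as before. For $V'=V^\varphi$ it is bounded because
$\int_\R N^4\Theta(N^2r,Nx)\,dr\le C(N^{-2}+|x|^2)^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:paths} and~\ref{thm:main}]
For every $\gamma$, Lemma~\ref{lem:limits} shows that the Laplace transforms of $F^N$ converge to
those of $F$. Together with Proposition~\ref{prop:IP}, it also shows that the first line of
\eqref{e:ZN} converges to the right-hand side of the first line of \eqref{e:Z}.

\emph{The case $\gamma<\sqrt2$.} Two independent Brownian motions in $\R^4$ with distinct starting
points never meet. So, by Skorokhod's representation theorem, the integrand in the second line of
\eqref{e:ZN} converges almost everywhere to that in \eqref{e:Z}. Suppose that the initial point is
bounded on $\{f\ne0\}$. Since $p_{N^2}\ge cN^{-4}$ on balls of radius $O(N)$, the measure
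$\WW^N\otimes\WW^N$ is bounded, on the support of the integrand, by a constant times the law
considered in Section~\ref{s:second}. Proposition~\ref{prop:UI} therefore gives uniform
integrability. If the final point is bounded instead, reverse time, which preserves $\WW^N$ and $I$.
In both cases $\bE Z^N(f)^2\to EZ(f)^2$.

It follows that, for every finite linear combination,
\[
\bE\Big(Z^N(f)-\sum_jc_j\mathcal E^N(\varphi_j)\Big)^2\longrightarrow
E\Big(Z(f)-\sum_jc_j\mathcal E(\varphi_j)\Big)^2 .
\]
The right-hand side can be made arbitrarily small, since the $\mathcal E(\varphi)$ span a dense
subspace of the square integrable functions of $F$. The approximating sums converge in law jointly
with $F^N$, for any finite number of functionals and times. This proves the joint convergence.

\emph{The case $\gamma>\sqrt2$.} Take $f(B)=\psi(B_{\bar t})$ and reverse time. By Fatou's lemma,
$\liminf\bE Z^N(f)^2$ is at least the second integral in \eqref{e:Z}. That integral is infinite, by
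the statement following \eqref{e:Hardy}. This proves Theorem~\ref{thm:main}(b).

\emph{The case of large $\gamma$.} We may assume that $f\ge0$ and $\int f\,d\WW=1$. Let
$\tilde{\mathbf P}$ be the law $\mathbf P$ of $\xi$ reweighted by $Z^N(f)$. By the convergence of the
first line of \eqref{e:ZN}, under $\tilde{\mathbf P}$ the field $F^N$ converges in finite-dimensional
distributions to
\[
\tilde F=F+\gamma\langle\delta_B,\cdot\,\rangle,
\]
where $B$ has law $f\,d\WW$ and is independent of $F$. We construct an event that distinguishes
$\tilde F$ from $F$.

Fix a nonzero $\varphi_0\ge0$ in $C_c((0,1)\times\R^4)$. For $n\ge1$, $r=(\bar t/n)^{1/2}$ and
$y=(y_0,\dots,y_{n-1})\in(\Z^4)^n$ set
\[
\varphi_y(t,x)=r^{-4}\sum_{j<n}\varphi_0(t/r^2-j,\ x/r-y_j).
\]
By scaling, $\langle\varphi_y,\varphi_y\rangle=c_0n$. Let $\zeta_j$ be the oscillation of $B/r$ on
$[jr^2,(j+1)r^2]$. For Brownian motion these variables are i.i.d., with a law that does not depend
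on $r$. For $y_j=\lfloor B_{jr^2}/r\rfloor$ we have
$\langle\delta_B,\varphi_y\rangle\ge c\sum_j(1+\zeta_j)^{-2}$. By the law of large numbers and
absolute continuity, with probability tending to one as $n\to\infty$, this $y$ satisfies
\[
\langle\delta_B,\varphi_y\rangle\ge c_1n,\qquad|y_0|\le n,\qquad\sum_j|y_{j+1}-y_j|\le c_2n .
\]
The last two conditions define a set $\mathcal Y_n$ with at most $e^{c_3n}$ elements. The constants
$c_0,\dots,c_3$ depend only on $\varphi_0$. Let $\Omega_n$ be the set of fields $G$ with
$\max_{y\in\mathcal Y_n}G(\varphi_y)>\gamma c_1n/2$. Then $P(\tilde F\in\Omega_n)\to1$, while
\[
P(F\in\Omega_n)\le\exp\big(c_3n-\gamma^2c_1^2n/8c_0\big)\to0
\qquad\text{if }\gamma>\gamma_\star:=\sqrt{8c_0c_3}/c_1 .
\]
The event $\Omega_n$ involves finitely many test functions, and its boundary is null for both limiting
fields. Since $\bE Z^N(f)\to1$ and
\[
\bE[Z^N(f)\wedge1]\le\mathbf P(F^N\in\Omega_n)+\bE Z^N(f)\;\tilde{\mathbf P}(F^N\notin\Omega_n),
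\]
the claim follows by sending first $N$ and then $n$ to infinity.
\end{proof}

\end{document}
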